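# Finiteness properties of general linear groups over finitely generated rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a finitely generated commutative ring and let $n\ge\max(2m+1,\ m+\dim R+1)$. We prove that $GL_n(R)$ is of type $F_m$ if and only if $K_1(R),\dots,K_m(R)$ are finitely generated. In particular, $SL_n(\mathbb Z[t])$ is of type $F_m$ for $n\ge 2m+1$. The proof applies the nerve method of Mirzaii and van der Kallen to a degree filtration of the Volodin complex.

## 1. Introduction

A group is of type $F_m$ if it has a classifying space with finite $m$-skeleton. It is of type $FP_m$ if its trivial module $\mathbb Z$ has a free resolution that is finitely generated through degree $m$. Both $F_1$ and $FP_1$ mean finite generation. For $m\ge2$, type $F_m$ is equivalent to type $FP_m$ together with finite presentability [Br].

We consider the following problem: *for which finitely generated commutative rings $R$ is $GL_n(R)$ of type $F_m$ when $n$ is large?*

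### Previous results

The arithmetic case is understood. Over rings of $S$-integers in number fields, $SL_n$ is of type $F_m$ for all $m$, by Borel and Serre [BS]. Over function fields the finiteness properties are given by the Rank Theorem of Bux, Köhl and Witzel [BKW], which extends work of Abels and Abramenko. For example, $SL_n(\mathbb F_q[t])$ is of type $F_{n-2}$ but not $F_{n-1}$.

For domains of Krull dimension at least two, the positive results known to me stop at $m=2$.

* Suslin [Su1] proved that $SL_n(\mathbb Z[x_1,\dots,x_k])$ is finitely generated for $n\ge3$.
* Rehmann and Soulé [RS], and Krstić and McCool [KM] in the noncommutative case, proved that the Steinberg group $St_n(R)$ of a finitely presented ring is finitely presented for $n\ge4$. With stability for $K_2$, this answers the problem for $m=2$.
* In the negative direction, Bux, Mohammadi and Wortman [BMW] proved that $SL_n(\mathbb Z[t])$ is not of type $FP_{n-1}$. See also [MW].

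To my knowledge it was open whether $SL_n(\mathbb Z[t])$ is of type $FP_3$ for any $n\ge2$.

### New results

Write $E_n(R)$ for the elementary group and $\operatorname{sr}(R)$ for the stable rank. We normalize it so that fields have stable rank $1$. For commutative Noetherian rings, Bass's bound is $\operatorname{sr}(R)\le\dim R+1$.

**Theorem 1.** *Let $R$ be a finitely generated commutative ring, let $m\ge1$, and let*
$$n\ge\max\big(2m+1,\ m+\operatorname{sr}(R)\big).$$

*(a) $E_n(R)$ is of type $F_m$ $\iff$ it is of type $FP_m$ $\iff$ $K_i(R)$ is finitely generated for $2\le i\le m$.*

*(b) $GL_n(R)$ is of type $F_m$ $\iff$ it is of type $FP_m$ $\iff$ $K_i(R)$ is finitely generated for $1\le i\le m$. In this case $SL_n(R)$ is also of type $F_m$.*

**Corollary 2.** *Let $\mathcal O$ be a finite field or a ring of $S$-integers in a global field, with $S$ finite. Let*
$$R=\mathcal O[x_1,\dots,x_k,y_1^{\pm1},\dots,y_l^{\pm1}].$$
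*Then $GL_n(R)$ and $SL_n(R)$ are of type $F_m$ for $n\ge\max(2m+1,\ m+\dim R+1)$. Moreover, $SL_n(\mathbb Z[t])$ is of type $F_m$ whenever $n\ge2m+1$.*

Thus the largest $m$ for which $SL_n(\mathbb Z[t])$ is of type $F_m$ lies between $\lfloor (n-1)/2\rfloor$ and $n-2$. It therefore grows linearly in $n$. We do not determine its exact value.

Bass's finite generation conjecture says that $K_i(R)$ is finitely generated for every $i\ge0$ and every regular finitely generated commutative ring $R$. Theorem 1 turns it into a statement about groups.

**Corollary 3.** *Bass's conjecture holds if and only if, for every such $R$ and every $m$, the group $GL_n(R)$ is of type $F_m$ for all large $n$.*

The main work is an unconditional theorem about the Volodin complex $V_n(R)$, defined in §2. Rings are associative and unital. Say that $R$ has *finite type* if there is a weak equivalence of simplicial rings $F_\bullet\to R$ in which each $F_p$ is a free associative ring on finitely many generators. Finitely generated commutative rings have finite type (Lemma 10).

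**Theorem 4.** *Let $R$ have finite type and let $n\ge2m+1$. There is a complex of finitely generated free $\mathbb ZE_n(R)$-modules and a chain map from it to $C_*(V_n(R))$ that is bijective on $H_i$ for $i<m$ and surjective on $H_m$.*

### Method

The method comes from Mirzaii and van der Kallen's paper on symplectic homology stability [MvdK, Theorems 4.3 and 4.7]. They cover a complex by pieces indexed by a second complex, and let the connectivity of a piece decrease as the dimension of its index increases. When an estimate falls one degree short, they show that the remaining homology comes from the lowest pieces, and kill it separately.

We use such a cover in §4, indexed by a cubical complex of degree bounds. We use another in §3, where a borderline degree is killed by rank one perturbations.

Bounding degrees by an integer vector is familiar from Soulé's work [So]. The cover in §3, by vertices without outgoing arrows, is modelled on Suslin's [Su3].

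## 2. Tools

Chain complexes lie in degrees $\ge0$. A complex is *$r$-acyclic* if $H_i=0$ for all $i\le r$.

For a nonempty set $X$, let $\Delta X$ be the contractible simplicial set whose $p$-simplices are all tuples in $X^{p+1}$. We use unnormalized chains. The relative chain complex of a pair of simplicial subsets has a basis consisting of the tuples in the first but not the second. We call it the complex *spanned by* those tuples. Faces outside the basis are set to zero.

We repeatedly use the Eilenberg–Zilber and Künneth theorems, and the following observation.

**(P)** If $\pi:G\to G'$ is a surjective group homomorphism, the preimage of a pair in $\Delta G'$ is isomorphic to the product of that pair with $\Delta(\ker\pi)$. Hence $\pi$ induces an isomorphism on relative homology.

Here is the chain-level form of the nerve theorem that we need.

**Lemma 5.** *Let $C$ be a complex of free abelian groups with a chosen basis, and let $\mathcal B$ be a finite simplicial or cubical complex. For each cell $Q$, let $C_Q\subseteq C$ be a subcomplex spanned by basis elements, with $C_Q\subseteq C_{Q'}$ whenever $Q'$ is a face of $Q$. Suppose that:*

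1. *for every basis element $s$, the subcomplex $\mathcal B(s)=\{Q:s\in C_Q\}$ is contractible;*
2. *every $C_Q$ is $(r-\dim Q)$-acyclic.*

*Then $C$ is $r$-acyclic.*

*Proof.* Form the double complex $\bigoplus_{\dim Q=p}(C_Q)_q$. For fixed $q$, it is the direct sum of the cellular chain complexes of the $\mathcal B(s)$, with $s$ of degree $q$. By (1), its total complex is quasi-isomorphic to $C$. By (2), its other spectral sequence has $E^1_{pq}=0$ for $p+q\le r$. ∎

**Lemma 6.** *Let $(\lambda_1,\dots,\lambda_q):U\to M_1\times\dots\times M_q$ be a surjective group homomorphism. The complex spanned by the tuples in $U$ on which every $\lambda_i$ is nonconstant is $(q-1)$-acyclic.*

*Proof.* By (P) it is quasi-isomorphic to $\bigotimes_i C_*(\Delta M_i,M_i)$, where $M_i\subseteq\Delta M_i$ denotes the constant tuples. Each factor is $0$-acyclic. ∎

### Finiteness of complexes

Call a complex $C$ of $\mathbb ZG$-modules *$m$-finite* if it receives a chain map with $m$-acyclic cone from a complex of finitely generated free modules. This is the usual notion of pseudo-coherence in a range. It is invariant under quasi-isomorphism and has the following standard properties.

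* **(F1)** A module placed in degree $i$ is $(m+i)$-finite if and only if it is of type $FP_m$. An $(m-1)$-acyclic complex is $m$-finite if and only if its $H_m$ is finitely generated.
* **(F2)** Let $C'\to C\to C''$ be an exact triangle. If $C'$ and $C''$ are $m$-finite, so is $C$. If $C'$ is $(m-1)$-finite and $C$ is $m$-finite, then $C''$ is $m$-finite. If $C$ is $(m-1)$-finite and $C''$ is $m$-finite, then $C'$ is $(m-1)$-finite.

Theorem 4 says that $C_*(V_n(R))$ is $m$-finite.

### The Volodin complex

The *differences* of a tuple $s=(g_0,\dots,g_p)$ of invertible matrices are the matrices $g_a^{-1}g_b$. The *graph* of $s$ has the matrix indices as vertices. It has an arrow $i\to j$ when
$$(g_a^{-1}g_b-1)_{ij}\ne0\quad\text{for some }a,b.$$
Call $s$ *triangular* if its graph has no directed cycles, counting loops as cycles. Equivalently, one ordering of the indices makes all differences upper unitriangular. The graph is invariant under left translation. All paths below are directed.

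Let $W_n(R)\subseteq\Delta GL_n(R)$ consist of the triangular tuples. Its identity component is $V_n(R)=W_n(R)\cap\Delta E_n(R)$.

## 3. The path lemma

In §§3–4, $A=\mathbb Z\langle Y\rangle$ is the free ring on a finite set $Y$, graded by word length. Put $A_a=0$ for $a<0$ and $\deg0=-\infty$. Multiplication gives isomorphisms
$$A_a\otimes A_b\cong A_{a+b}\qquad(a,b\ge0).\tag{1}$$

Let $I$ be a nonempty finite set with a level function $d:I\to\mathbb Z$. Let $T\subseteq I$ be the set where $d$ is largest. Let $P(I)$ be the unit group of the ring of $I\times I$ matrices whose $(i,j)$-entry lies in $A_{d_i-d_j}$.

For an integer $e\le\min d$ and a finitely generated free abelian group $M$, define the group
$$\Gamma(I,e,M)=\left\{\begin{pmatrix}g&v\\0&1\end{pmatrix}: g\in P(I),\ v\in\bigoplus_{i\in I}A_{d_i-e}\otimes M\right\}.$$
Call the last index $\infty$. A tuple in this group has a graph on $I\cup\{\infty\}$, defined as before.

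Let $C(I,e,M)$ be the complex spanned by the triangular tuples in which **every vertex of $T$ has a path to $\infty$**. It is a quotient of the chain complex of all triangular tuples.

A homomorphism $M\to M'$ can only delete arrows to $\infty$. So $C(I,e,M)$ is a functor of $M$, not necessarily additive, and $C(I,e,0)=0$.

**Lemma 7.** *The complex $C(I,e,M)$ is $(|I|-1)$-acyclic.*

*Proof.* We use induction on $|I|$, for all $d,e,M$ at once. By (1), replacing $M$ with $A_{\min d-e}\otimes M$ lets us assume $e=\min d$.

**Step 1: the case $I=T$.** Here the group is $M^I\rtimes GL_I(\mathbb Z)$. Filter the complex by the transitive closure $\sigma$ of the graph, which is a strict partial order. Let $U_\sigma$ be the group of elements $\gamma$ for which $\gamma-1$ is supported on $\sigma$.

The entries at the covering pairs of $\sigma$ are homomorphisms from $U_\sigma$ to $\mathbb Z$ or $M$, and they are jointly surjective. A tuple in $U_\sigma$ has transitive closure exactly $\sigma$ if and only if all these homomorphisms are nonconstant on it. So the graded piece for $\sigma$ is a sum, over the cosets of $U_\sigma$, of complexes as in Lemma 6.

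For each $\sigma$ that occurs, every vertex of $I$ begins a covering pair. There are thus at least $|I|$ covering pairs, and the piece is $(|I|-1)$-acyclic.

**Step 2: a cover.** Now suppose $I\ne T$. The lowest level $L=d^{-1}(e)$ is disjoint from $T$. Arrows from $L$ end in $L\cup\{\infty\}$. Hence, in any triangular tuple, some vertex of $L$ has no arrow to $I$.

For $\varnothing\ne H\subseteq L$, let $C_H$ be the subcomplex spanned by the tuples in which no vertex of $H$ has an arrow to $I$. Apply Lemma 5 with $\mathcal B$ the simplex on $L$. Each $\mathcal B(s)$ is a nonempty simplex. It therefore suffices to show that $C_H$ is $r$-acyclic, where
$$I'=I\setminus H,\qquad r=|I'|.$$

Let $\Gamma_H\subseteq\Gamma(I,e,M)$ be the subgroup in which the rows of $g$ indexed by $H$ are those of the identity matrix. Then $C_H$ is a sum, over the cosets of $\Gamma_H$, of copies of the complex $\mathcal D$ spanned by its tuples in $\Gamma_H$. We must show that $\mathcal D$ is $r$-acyclic.

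**Step 3: generators in the borderline degree.** Using blocks $(I',H,\infty)$, write each element of $\Gamma_H$ uniquely as
$$\gamma=\gamma'\tau(\mu),\qquad
\gamma'=\begin{pmatrix}g&u&v\\0&1&0\\0&0&1\end{pmatrix},\qquad
\tau(\mu)=\begin{pmatrix}1&0&0\\0&1&\mu\\0&0&1\end{pmatrix},$$
with $\mu\in M^H$. Regard $\gamma'$ as an element of $\Gamma(I',e,\mathbb Z^H\oplus M)$.

Consider a tuple $(\gamma_a)=(\gamma'_a\tau(\mu_a))$. If the first block row of $\gamma_a'^{-1}\gamma'_b$ is $(g,u,v)$, then
$$\gamma_a^{-1}\gamma_b=\begin{pmatrix}g&u&v+u\mu_b\\0&1&\mu_b-\mu_a\\0&0&1\end{pmatrix}.\tag{2}$$
In particular, $(\gamma_a)$ is triangular if and only if $(\gamma'_a)$ is.

Let $K$ be the set of $h\in H$ for which $\mu_a(h)$ is nonconstant in $a$. These are exactly the vertices of $H$ with an arrow to $\infty$. Let $\nu\in M^{H\setminus K}$ record the remaining, constant, values. Define
$$\rho_{K,\nu}:\mathbb Z^H\oplus M\longrightarrow\mathbb Z^K\oplus M$$
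to be the identity on $\mathbb Z^K\oplus M$ and to send the basis vector $\varepsilon_h$ to $\nu(h)$ for $h\notin K$.

A vertex $i\in I'$ has an arrow to $K\cup\{\infty\}$ in $(\gamma_a)$ if and only if it has an arrow to $\infty$ in $(\rho_{K,\nu}\gamma'_a)$. Indeed, by (2), both conditions fail exactly when every difference satisfies
$$u_{ih}=0\ \ (h\in K),\qquad v_i+\sum_{h\notin K}u_{ih}\otimes\nu(h)=0.$$
So a vertex of $T$ has a path to $\infty$ in one of these tuples if and only if it has one in the other.

Filter $\mathcal D$ by $|K|$. The graded pieces split according to $(K,\nu)$. By the preceding paragraph and (P), the summand for $(K,\nu)$ is quasi-isomorphic to
$$C(I',e,\mathbb Z^K\oplus M)\otimes C_*(\Delta M,M)^{\otimes|K|}.$$
By induction this is $(r+|K|-1)$-acyclic. Hence $\mathcal D$ is $(r-1)$-acyclic, and $H_r(\mathcal D)$ is generated by the images of the pieces with $K=\varnothing$.

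Put $\Phi(N)=H_r(C(I',e,N))$ and $\rho_\nu=\rho_{\varnothing,\nu}$. The map $\rho_\nu$ identifies $H_r$ of the piece $(\varnothing,\nu)$ with $\Phi(M)$. We obtain maps
$$\iota_\nu:\Phi(M)\to H_r(\mathcal D)\qquad(\nu\in M^H)$$
whose images generate $H_r(\mathcal D)$.

**Step 4: killing the generators.** Suppose a vertex of $T$ has no path to $\infty$ in $(\gamma'_a)$. By (2), it has none in $(\gamma'_a\tau(\mu_a))$, for any choice of the $\mu_a$. Multiplication therefore induces a chain map
$$C(I',e,\mathbb Z^H\oplus M)\otimes C_*(\Delta(M^H))\longrightarrow\mathcal D.$$
Since $\Delta(M^H)$ is connected, the maps $\gamma'\mapsto\gamma'\tau(\nu)$ all induce the same map on homology. In other words,
$$\iota_\nu\circ\Phi(\rho_\nu)\quad\text{is independent of }\nu.\tag{3}$$
Precomposing with the inclusion $M\to\mathbb Z^H\oplus M$ shows that all the $\iota_\nu$ equal one map $\iota$. By Step 3, $\iota$ is surjective.

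Fix $h\in H$. Let $f:M\to M$ and $\lambda:M\to\mathbb Z$ be homomorphisms, and let $x\in M$. Define $\theta:M\to\mathbb Z^H\oplus M$ by $\theta(y)=(\lambda(y)\varepsilon_h,f(y))$, and choose $\nu$ with $\nu(h)=x$. Then $\rho_0\theta=f$ and $\rho_\nu\theta=f+x\lambda$. So (3) gives
$$\iota\circ\Phi(f)=\iota\circ\Phi(f+x\lambda).$$
The identity of $M$ is a finite sum of maps $x\lambda$. Hence $\iota=\iota\circ\Phi(0_M)$, where $0_M$ is the zero endomorphism. But $\Phi(0_M)$ factors through $H_r(C(I',e,0))=0$. Thus $\iota=0$, and $H_r(\mathcal D)=0$. ∎

## 4. The Volodin complex of a free ring

Let $s$ be a triangular tuple in $GL_n(A)$. Give each arrow $i\to j$ the weight
$$w_{ij}(s)=\max_{a,b}\deg(g_a^{-1}g_b)_{ij}.$$
The weight of a path is the sum of the weights of its arrows. Let $\ell_{ij}(s)$ be the largest weight of a nontrivial path from $i$ to $j$, or $-\infty$ if there is none. Call the matrix $\ell(s)$ the *type* of $s$.

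A type $\ell$ satisfies $\ell_{ii}=-\infty$ and $\ell_{ij}\ge\ell_{ik}+\ell_{kj}$. For any matrix with these properties,
$$U_\ell=\{g:\deg(g-1)_{ij}\le\ell_{ij}\text{ for all }i,j\}$$
is a finitely generated nilpotent subgroup of $E_n(A)$. The tuples of type $\le\ell$ are exactly the tuples contained in a single left coset of $U_\ell$.

Let $W^D\subseteq W_n(A)$ consist of the tuples all of whose paths have weight at most $D$. These simplicial subsets exhaust $W_n(A)$.

**Proposition 8.** *If $n\ge2m+1$ and $D\ge2$, then $C_*(W^D,W^{D-1})$ is $m$-acyclic.*

*Proof.* For $s\in W^D$, let $T(s)$ be the set of vertices at which a path of weight $D$ starts. It can only shrink on passing to a face, and it is empty exactly on $W^{D-1}$. Filter by $|T(s)|$. It suffices to fix a nonempty set $T$ and prove that the complex $C_T$ spanned by the $s\in W^D$ with $T(s)=T$ is $m$-acyclic.

**Step 1: the index complex.** A *box* is a cube $Q=\prod_{i=1}^n[a_i,b_i]$ with integer endpoints and $b_i-a_i\in\{0,1\}$, such that:

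* $a_i=b_i=D$ for $i\in T$;
* $0\le a_i\le b_i\le D-1$ for $i\notin T$;
* $a_i=0$ for at most $m$ indices $i$.

The boxes form a finite cubical complex $\mathcal B$. Say that $s$ *fits* $Q$ if
$$w_{ij}(s)\le a_i-b_j\quad\text{for every arrow }i\to j.$$
This is preserved on passing to faces of $s$ or of $Q$. Summing along paths shows that it is equivalent to $\ell_{ij}(s)\le a_i-b_j$ for all $i,j$. So the complex $\mathcal B(s)$ of boxes that $s$ fits depends only on the type of $s$.

*Claim. If $T(s)=T$, then $\mathcal B(s)$ is contractible or empty. If it is empty, at least $m+1$ vertices have an incoming arrow.*

Order the vertices so that all arrows go forward. In that order, define $x_j^*=D$ for $j\in T$, and
$$x_j^*=\min\big(\{D-1\}\cup\{x_i^*-w_{ij}:i\to j\}\big)\qquad(j\notin T).$$
By induction, $x_j^*$ is at least the weight of every path starting at $j$, including the trivial path. In particular $x_j^*\ge0$. An arrow ending in $T$ must start in $T$ and have weight zero. Thus $w_{ij}\le x_i^*-x_j^*$ for every arrow.

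If $\mathcal B(s)$ is empty, the point $x^*$ is therefore not a box, so it has more than $m$ zero coordinates. Since $D-1>0$, each of the corresponding vertices has an incoming arrow.

In general, $\mathcal B(s)$ is the set of $x\in\mathbb R^n$ such that $x_i=D$ on $T$, $0\le x_i\le D-1$ off $T$, at most $m$ coordinates are less than $1$, and
$$\lfloor x_i\rfloor-\lceil x_j\rceil\ge w_{ij}\quad\text{for every arrow }i\to j.$$
Every such point satisfies $x\le x^*$, by induction along the ordering. Increase the coordinates linearly to their values at $x^*$, one at a time, in that order.

While $x_j$ moves, the inequalities for arrows into $j$ hold because the earlier coordinates already agree with $x^*$. The inequalities for arrows out of $j$ only improve. The number of coordinates less than $1$ does not increase. This contracts $\mathcal B(s)$ whenever it is nonempty, and proves the claim.

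**Step 2: tuples that fit no box.** Let $C_T'\subseteq C_T$ be the subcomplex spanned by the tuples that fit some box. We show that $C_T/C'_T$ is $m$-acyclic.

Filter this quotient by type. Each graded piece is spanned by all tuples of one type $\ell$.

Call a pair $(i,j)$ *indecomposable* if $\ell_{ij}\ge0$ and $\ell_{ij}>\ell_{ik}+\ell_{kj}$ for every $k$. For such a pair, taking the component of degree $\ell_{ij}$ of the $(i,j)$-entry is a homomorphism $U_\ell\to A_{\ell_{ij}}$. These homomorphisms are jointly surjective.

A tuple in $U_\ell$ has type exactly $\ell$ if and only if all these homomorphisms are nonconstant on it. Indeed, an indecomposable pair can attain its weight only through a single arrow, and every finite $\ell_{ij}$ is a sum along a chain of indecomposable pairs.

Every vertex $j$ with an incoming arrow ends an indecomposable pair: in an ordering as in Step 1, take the last $i$ with $\ell_{ij}\ge0$. By the claim there are at least $m+1$ indecomposable pairs. Lemma 6, applied to each coset of $U_\ell$, shows that the graded piece is $m$-acyclic.

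**Step 3: tuples that fit a given box.** Let $C_{T,Q}\subseteq C'_T$ be spanned by the tuples that fit $Q$. By Lemma 5 and the claim, it remains to prove that $C_{T,Q}$ is $(m-\dim Q)$-acyclic.

Put
$$J=\{i:a_i=b_i\},\qquad S=\{i\in J:a_i=0\},\qquad I=J\setminus S.$$
Give $J$ and $I$ the level function $d_i=a_i$. The top level of $I$ is $T$, and
$$|I|=n-\dim Q-|S|\ge m+1-\dim Q.\tag{4}$$

The matrices with integer diagonal entries and with $\deg g_{ij}\le a_i-b_j$ for $i\ne j$ form a ring. On this ring, $g\mapsto g_{ii}$ is multiplicative for $i\notin J$. Let $G_Q$ be the group of its units with $g_{ii}=1$ for all $i\notin J$. A triangular tuple fits $Q$ if and only if it lies in a single left coset of $G_Q$.

For $i,j\in J$, let $\pi(g)_{ij}$ be the homogeneous component of $g_{ij}$ of degree $a_i-a_j$. In a matrix product, a term passing through an index outside $J$ has degree less than $a_i-a_j$. Hence
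$$\pi:G_Q\to P(J)$$
is a homomorphism. It is surjective, since we can extend an element of $P(J)$ by an identity block.

Let $s$ be a tuple in $G_Q$. We make two observations.

* *The tuple $s$ is triangular if and only if $\pi(s)$ is.* An arrow $i\to j$ with $i\ne j$ requires $a_i\ge b_j$, and loops occur only in $J$. So every cycle lies in a single level of $J$. The entries there are integers, and $\pi$ does not change them.
* *If $s$ is triangular, then $s\in W^D$, and $T(s)=T$ if and only if every vertex of $T$ has a path to $S$ in $\pi(s)$.* A path from $i$ to $j$ has weight at most $a_i-b_j-\sum_k(b_k-a_k)\le D$, where $k$ runs over its interior vertices. Its weight is $D$ exactly when it starts in $T$, ends in $S$, stays in $J$, and attains the degree bound on every arrow. The last condition says that its arrows survive in $\pi(s)$.

By (P), $C_{T,Q}$ is therefore quasi-isomorphic to a sum of copies of the complex $\overline C$ spanned by the triangular tuples in $P(J)$ in which every vertex of $T$ has a path to $S$.

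Each element of $P(J)$ factors uniquely, in blocks $(I,S)$, as
$$\begin{pmatrix}g&v\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&h\end{pmatrix}.$$
The first factor lies in $\Gamma(I,0,\mathbb Z^S)$, and $h\in GL_S(\mathbb Z)$. A tuple is triangular exactly when both tuples of factors are. In a difference, the second factors multiply the upper right block on the right by an invertible matrix. This does not change which rows of that block vanish, so the path condition depends only on the first factors. Consequently
$$\overline C\simeq C(I,0,\mathbb Z^S)\otimes C_*(W_{|S|}(\mathbb Z)).$$
If $S$ is empty, both sides are zero. By Lemma 7, $\overline C$ is $(|I|-1)$-acyclic. By (4), this is what we needed. ∎

**Corollary 9.** *If $n\ge2m+1$, then $C_*(V_n(A))$ is $m$-finite over $\mathbb ZE_n(A)$.*

*Proof.* Put $V^1=W^1\cap V_n(A)$. Proposition 8 shows that $C_*(W_n(A),W^1)$ is $m$-acyclic. So is its direct summand $C_*(V_n(A),V^1)$. It therefore suffices to treat $V^1$.

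The simplicial set $V^1$ is the union of the finitely many invariant subsets
$$V_\ell=\coprod_{gU_\ell\in E_n(A)/U_\ell}\Delta(gU_\ell),\qquad \ell_{ij}\in\{-\infty,0,1\}.$$
This family is closed under intersection, which corresponds to the entrywise minimum. The chain complex of $V_\ell$ resolves $\mathbb Z[E_n(A)/U_\ell]$. This module is of type $FP_\infty$, because $U_\ell$ is finitely generated nilpotent. Now apply the Mayer–Vietoris sequences and (F2). ∎

## 5. From free rings to general rings

**Proof of Theorem 4.** For a strict partial order $\sigma$ on $\{1,\dots,n\}$, let $U_\sigma(R)$ be the group of matrices $g$ with $g-1$ supported on $\sigma$. The group $E_n(R)$ acts freely on $V_n(R)$, with quotient the union of nerves
$$X_n(R)=\bigcup_\sigma BU_\sigma(R).$$

Choose $F_\bullet\to R$ as in the definition of finite type. As a simplicial set, $U_\sigma(F_\bullet)$ is a finite product of copies of $F_\bullet$. So $U_\sigma(F_\bullet)\to U_\sigma(R)$ is a weak equivalence of simplicial groups, and it induces a weak equivalence of classifying spaces. Since $U_\sigma\cap U_\tau=U_{\sigma\cap\tau}$, gluing over the finitely many $\sigma$ gives a weak equivalence
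$$\operatorname{diag}X_n(F_\bullet)\longrightarrow X_n(R).$$

Pull back the covering $V_n(R)\to X_n(R)$. It follows that $C_*(V_n(R))$ is equivariantly quasi-isomorphic to the total complex of a double complex with $p$-th column
$$\mathbb ZE_n(R)\otimes_{\mathbb ZE_n(F_p)}C_*(V_n(F_p)).$$
Extension of scalars preserves $m$-acyclicity of complexes of free modules, and therefore preserves their $m$-finiteness. Each column is thus $m$-finite, by Corollary 9. By (F2), the subcomplex formed by the columns $p\le m$ is $m$-finite. The quotient by it is zero through degree $m$. ∎

The next lemma uses the familiar step-by-step construction of simplicial resolutions, due to André and Quillen.

**Lemma 10.** *Every finitely generated commutative ring $R$ has finite type.*

*Proof.* The ring $R\otimes R$ is Noetherian. Each $\operatorname{Tor}^{\mathbb Z}_j(R,R)$ is a finitely generated $R$-bimodule. To see this, resolve $R$ by finitely generated free modules over a polynomial ring mapping onto $R$, and tensor this resolution with itself over $\mathbb Z$.

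Let $A=\mathbb Z\langle Y\rangle\to R$ be any homomorphism, with $Y$ finite. The bimodule resolution
$$0\to A\otimes\mathbb Z^Y\otimes A\to A\otimes A\to A\to0$$
gives an exact triangle
$$(R\otimes^{\mathbf L}_{\mathbb Z}R)^{Y}\to R\otimes^{\mathbf L}_{\mathbb Z}R\to R\otimes^{\mathbf L}_AR.$$
So every $\operatorname{Tor}_j^A(R,R)$ is also a finitely generated $R$-bimodule.

The ring $R$ is finitely presented as an associative ring. Start with the constant free ring on its generators, and attach one $1$-cell for each relation. This gives the case $q=1$ of the following data: a simplicial ring $F$, free of finite rank in each degree, with $\pi_0F=R$ and $\pi_iF=0$ for $0<i<q$.

Given such an $F$, put $\mathfrak a=\ker(F\to R)$. Then $\pi_i\mathfrak a=0$ for $i<q$, and $\pi_q\mathfrak a=\pi_qF$. We use derived tensor products of simplicial modules [Q, II.6]. The triangle $R\otimes_F^{\mathbf L}\mathfrak a\to R\to R\otimes_F^{\mathbf L}R$ gives bimodule isomorphisms
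$$\pi_{q+1}(R\otimes_F^{\mathbf L}R)\cong\pi_q(R\otimes_F^{\mathbf L}\mathfrak a)\cong R\otimes_{\pi_0F}\pi_q\mathfrak a\cong\pi_qF.$$
The spectral sequence
$$E^1_{pj}=\operatorname{Tor}_j^{F_p}(R,R)\Longrightarrow\pi_{p+j}(R\otimes_F^{\mathbf L}R)$$
now shows that $\pi_qF$ is a finitely generated bimodule.

Attach one $(q+1)$-cell for each of finitely many bimodule generators, by pushout along $\mathbb Z\langle\partial\Delta^{q+1}\rangle\to\mathbb Z\langle\Delta^{q+1}\rangle$. This adds finitely many free generators in each degree, and none in degrees $\le q$. So it preserves $\pi_i$ for $i<q$ and is surjective on $\pi_q$. The chosen generators die, so the new $\pi_q$ is zero.

Iterate. Each simplicial degree changes only finitely often, so the union is the required resolution. ∎

## 6. Proofs of the main results

We use the following published results. Put $K_{i,n}(R)=\pi_{i-1}W_n(R)$ and $V_\infty(R)=\bigcup_nV_n(R)$.

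* **(S1)** The space $V_\infty(R)$ is homotopy equivalent to the identity component of $\Omega BGL(R)^+$ [Su2]. Thus $\pi_iV_\infty(R)=K_{i+1}(R)$ for $i\ge1$.
* **(S2)** The map $K_{i,n}(R)\to K_{i,n+1}(R)$ is surjective for $n\ge\operatorname{sr}(R)+i-1$ and bijective for $n\ge\operatorname{sr}(R)+i$ [Su3]. This extends the classical stability theorems: $GL_n(R)/E_n(R)\cong K_1(R)$ for $n\ge\operatorname{sr}(R)+1$, and $\ker(St_n(R)\to E_n(R))\cong K_2(R)$ for $n\ge\operatorname{sr}(R)+2$.
* **(S3)** The map $H_i(GL_n(R);\mathbb Z)\to H_i(GL(R);\mathbb Z)$ is bijective for $n\ge\max(2i+1,\ \operatorname{sr}(R)+i)$ [Su3].
* **(S4)** If $R$ is a finitely presented ring and $n\ge4$, then $St_n(R)$ is finitely presented [KM, Theorem 3].
* **(S5)** For a connected $H$-space, the homotopy groups through degree $r$ are finitely generated if and only if the integral homology groups through degree $r$ are. This is Serre's theorem.

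**Proof of Theorem 1(a).** Put $E=E_n(R)$ and $C=C_*(V_n(R))$. By Lemma 10 and Theorem 4, $C$ is $m$-finite over $\mathbb ZE$. By (S2), the map $V_n(R)\to V_\infty(R)$ is $m$-connected, so
$$H_i(C)\cong H_i(V_\infty(R))\qquad(i\le m-1).\tag{5}$$

The action of $E$ on these groups is trivial. Indeed, any class in $H_*(V_\infty(R))$ comes from some $V_N(R)$ with $N\ge n$. Let $u$ be an elementary matrix in position $(k,N+1)$ or $(N+1,k)$. If $(g_0,\dots,g_p)$ is a triangular tuple in $E_N(R)$, then $(g_0,\dots,g_p,ug_0,\dots,ug_p)$ is triangular too: the new vertex $N+1$ has only incoming arrows or only outgoing arrows. The prism homotopy shows that $u$ fixes the class. Such matrices generate $E_{N+1}(R)$, which contains $E$.

Let $C^+=\tau_{\ge1}C$. There is an exact triangle $C^+\to C\to\mathbb Z$. We prove by induction on $j$, for $0\le j\le m$, that
$$E\text{ is of type }FP_j\iff H_i(C^+)\text{ is a finitely generated abelian group for all }i<j.\tag{6}$$

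For $j=0$ both sides hold. For $j\ge1$, each side implies its own version for $j-1$. By induction we may thus assume that $E$ is of type $FP_{j-1}$ and that $H_i(C^+)$ is finitely generated for $i\le j-2$.

These homology groups are finitely generated abelian groups with trivial action, so they are $\mathbb ZE$-modules of type $FP_{j-1}$. They lie in degrees $\ge1$. By (F1) and (F2), $\tau_{\le j-2}C^+$ is therefore $j$-finite. Using (F2) twice and then (F1), we get
$$\begin{aligned}
\mathbb Z\text{ is }j\text{-finite}
&\iff C^+\text{ is }(j-1)\text{-finite}\\
&\iff\tau_{\ge j-1}C^+\text{ is }(j-1)\text{-finite}\\
&\iff H_{j-1}(C^+)\text{ is finitely generated over }\mathbb ZE.
\end{aligned}$$
Since the action is trivial, this proves (6).

By (5), (6), (S1) and (S5), the group $E$ is of type $FP_m$ if and only if $K_2(R),\dots,K_m(R)$ are finitely generated.

It remains to pass from $FP_m$ to $F_m$ when $m\ge2$. Then $n\ge5$ and $n\ge\operatorname{sr}(R)+2$. By (S2) and (S4), $E$ is the quotient of a finitely presented group by the finitely generated group $K_2(R)$. So $E$ is finitely presented, and hence of type $F_m$. ∎

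**Proof of Theorem 1(b).** Suppose $K_1(R),\dots,K_m(R)$ are finitely generated. By (a), $E_n(R)$ is of type $F_m$. By (S2), both $GL_n(R)/E_n(R)$ and $SL_n(R)/E_n(R)$ are finitely generated abelian groups. Type $F_m$ is closed under extensions, so $GL_n(R)$ and $SL_n(R)$ are of type $F_m$.

Conversely, suppose $GL_n(R)$ is of type $FP_m$. Its integral homology is then finitely generated through degree $m$. By (S3), so is that of the connected $H$-space $BGL(R)^+$. Now apply (S5). ∎

Commutativity was used only to obtain finite type and to speak of $SL_n$. The assertions about $E_n$ and $GL_n$ therefore hold for every ring of finite type and finite stable rank. Such a ring is finitely presented, being the coequalizer of $F_1\rightrightarrows F_0$.

**Proof of Corollary 2.** The ring $\mathcal O$ is regular, and its $K$-groups are finitely generated by theorems of Quillen [W, Chapter IV]. The fundamental theorem for regular rings [W, Chapter V] gives
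$$K_i(R)\cong\bigoplus_{j=0}^{\min(i,l)}K_{i-j}(\mathcal O)^{\binom lj}.$$
So Theorem 1 applies, with $\operatorname{sr}(R)\le\dim R+1$.

For $\mathbb Z[t]$ the resulting bound is $n\ge\max(2m+1,m+3)$. This equals $2m+1$ when $m\ge2$. The remaining case $m=1$, $n=3$ is Suslin's theorem [Su1]. ∎

**Proof of Corollary 3.** Theorem 1(b) gives the equivalence for the groups $K_i$ with $i\ge1$. The group $K_0(R)$ is a direct summand of $K_1(R[y^{\pm1}])$, and $R[y^{\pm1}]$ is again regular and finitely generated. So the case $i=0$ follows from the others. ∎
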